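\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\lra}{\longrightarrow}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\sHom}{\mathcal{H}om}
\numberwithin{equation}{section}

\begin{document}

\title[Brill--Noether existence and Butler's conjecture]{On Brill--Noether existence in all ranks and Butler's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a general curve of genus $g$. We prove that, if $k,l>n$ and $kl\le n^2(g-3)$, then $X$ carries a stable bundle of rank $n$ with $h^0=k$, $h^1=l$ and injective Petri map. The expected dimension is positive exactly when $kl\le n^2(g-1)$, so this is a Brill--Noether existence theorem for every rank, with a loss of two in the genus. We also prove that Butler's conjecture holds on a generically smooth component of the space of generated coherent systems of type $(n,d,n+m)$, provided that $d>2(n+m)$ and that $d$ exceeds the Brill--Noether bound by $2\min\{n,m\}$.
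\end{abstract}
\maketitle

\section{Introduction}\label{intro}

Let $X$ be a smooth complex projective curve of genus $g\ge2$, and let $B(n,d,k)$ be the locus of stable bundles on $X$ of rank $n$ and degree $d$ with at least $k$ independent sections. Put
\[
l:=k-d+n(g-1),\qquad \beta(n,d,k):=n^2(g-1)+1-kl .
\]
A bundle with $h^0=k$ has $h^1=l$, and for $l\ge0$ the Brill--Noether number $\beta(n,d,k)$ is the expected dimension of $B(n,d,k)$. When $n=1$, the existence theorem of Kempf and Kleiman--Laksov says that $B(1,d,k)\ne\emptyset$ if $\beta(1,d,k)\ge0$. The first problem of higher rank Brill--Noether theory is to find the counterpart of this theorem for $n\ge2$ \cite[Questions 2.1 and 3.2]{new}.

The answer is known for $k\le n$ \cite{bgn,bgmmn}, hence for $l\le n$ by Serre duality, and also for small slopes \cite{mer}. Beyond these cases, the main general result is due to Teixidor i Bigas \cite{te} and Mercat \cite{mer2} (see \cite{clt} for generic smoothness). Up to boundary cases, their hypothesis is
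\begin{equation}\label{eqtm}
\lceil k/n\rceil\,\lceil l/n\rceil\le g-1 .
\end{equation}
In the plane with coordinates $(d/n,k/n)$ this defines a polygonal region, which has been enlarged in \cite{bmno,bpn}. The condition $\beta>0$ is \eqref{eqtm} without the rounding, and defines the region under a hyperbola, the \emph{Brill--Noether curve}. The rounding can increase the left side of \eqref{eqtm} by about $(k+l)/n$. On the Brill--Noether curve this is at least $2\sqrt{g-1}$, and it is of order $g$ when $k/n$ is bounded. Our first theorem reduces the loss to $2$, for all ranks, degrees and genera.

\begin{theorem}[\bf Theorem \ref{thmA}]
Suppose that $k,l>n$ and that $\beta(n,d,k)>2n^2$, that is,
\[
kl\le n^2(g-3).
\]
\begin{enumerate}
\item[(i)] On a general curve of genus $g$, $B(n,d,k)$ has a generically smooth component of dimension $\beta(n,d,k)$.
\item[(ii)] Every smooth curve of genus $g$ carries a semistable bundle of rank $n$ and degree $d$ with $h^0\ge k$.
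\end{enumerate}
\end{theorem}

A lower bound on $\beta$ which is quadratic in $n$ cannot be avoided in such a statement (Remark \ref{remsharp}).

Our second aim concerns Butler's conjecture. A generated coherent system $(E,V)$ of type $(n,d,n+m)$ gives an exact sequence
\begin{equation}\label{eqM}
0\lra M_{V,E}\lra V\otimes\cO_X\lra E\lra0 .
\end{equation}
If $h^0(E^*)=0$, the \emph{dual span} $D(E,V):=(M_{V,E}^*,V^*)$ is a generated coherent system of type $(m,d,n+m)$. Following Brambila-Paz, Mata-Guti\'errez, Newstead and Ortega \cite{bmgno}, we write $S_0(n,d,n+m)$ for the space of generated coherent systems which are $\alpha$-stable for small $\alpha>0$, and $T(n,d,n+m)$ for the open subset where $D(E,V)\in S_0(m,d,n+m)$. Butler's conjecture \cite{but} amounts to saying that, on a general curve, $T$ is dense in $S_0$ for both types \cite[Theorem 3.9]{bmgno}.

For $n=1$, see \cite{bbn,fl,bpn}. In higher rank there are results for large degree \cite{br,bmgno}, and for $n=2$ with four or five sections \cite{bmgno,chl,bo}. Recently Feyzbakhsh, Novik and Ortega proved the conjecture for $g\ge8$ and $d>n(2g-2)$ \cite{fno}. For special bundles of arbitrary rank much less is known, even about the non-emptiness of $S_0$ (see \cite{te2} and \cite[Remark 3.5]{bmgno}). Note that $\beta(n,d,n+m)>0$ if and only if $d\ge n+m+\frac{nm(g-1)}{n+m}$.

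\begin{theorem}[\bf Theorem \ref{thmB}]
Let $X$ be a general curve of genus $g\ge2$ and let $n,m\ge1$. Suppose that $d>2(n+m)$ and
\[
d\ge n+m+\frac{nm(g-1)}{n+m}+2\min\{n,m\}.
\]
Then there is a generated coherent system $(E,V)$ of type $(n,d,n+m)$ such that $E$ and $M_{V,E}$ are stable and the Petri map is injective. In particular $T(n,d,n+m)\neq\emptyset$, and $D$ defines a birational map between generically smooth components of $S_0(n,d,n+m)$ and $S_0(m,d,n+m)$ of the expected dimension.
\end{theorem}

We make no assertion about other components of $S_0$, and we do not settle the non-emptiness of $B(n,d,k)$ throughout the range $0\le\beta\le2n^2$.

Both theorems are proved by specializing $X$ to two elliptic curves $Y_1$ and $Y_2$ meeting in $g-1$ points. Related degenerations appear in rank one in the work of Caporaso \cite{cap}, who uses two rational curves, and of Farkas and Larson \cite{fl}. We put a complete coherent system on $Y_1$. Its extensions across $Y_2$ are then governed by one bundle $N$ of rank $k$ on $Y_2$, and the main point is that $N$ is close to being semistable. To see this, we realize $N$ as the restriction to a fibre of a Fourier--Mukai transform of the ideal sheaf of general points of $Y_1\times Y_2$, and we vary the polarization. Walls which destabilize the general sheaf on an abelian surface have been classified by Minamide, Yanagida and Yoshioka \cite{myy,yy}. We give a direct proof of the case we need, using Mukai's symplectic form \cite{muk}, and translate the result into a statement about Farey fractions.

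Section \ref{secrev} contains background and a smoothing lemma. The bundle $N$ is studied in Section \ref{secN}. The two theorems are proved in Sections \ref{secB} and \ref{secT}.

\smallskip
Notation: We write $n_A$, $d_A$ and $\mu(A)$ for the rank, degree and slope of a bundle $A$ on a curve, and $\mu^+(A)$, $\mu^-(A)$ for its largest and smallest Harder--Narasimhan slopes. We put $\hom=\dim\Hom$ and $\chi(A,B)=\sum(-1)^i\dim\Ext^i(A,B)$. For a generated bundle $A$, we abbreviate $M_{H^0(A),A}$ to $M_A$.

\section{Review of coherent systems and elliptic curves}\label{secrev}

A coherent system $(E,V)$ of type $(n,d,k)$ consists of a bundle $E$ of rank $n$ and degree $d$ and a $k$-dimensional subspace $V\subset H^0(E)$. Its \emph{Petri map} is
\[
V\otimes H^0(E^*\otimes\omega_X)\lra H^0(E\otimes E^*\otimes\omega_X).
\]
These definitions also make sense on a nodal curve. Suppose that $X$ is smooth, that $E$ is stable and that the Petri map is injective. Then $(E,V)$ is $\alpha$-stable for small $\alpha>0$, and the moduli space of coherent systems is smooth of dimension $\beta(n,d,k)$ at $(E,V)$. If $V=H^0(E)$, the same holds for $B(n,d,k)$ at $E$ (see \cite{bgmn,new}).

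\begin{remark}\label{remell}
We use the following facts about bundles on an elliptic curve $Y$.
\begin{enumerate}
\item Simple bundles are stable. Stable bundles of rank $r$ and degree $c$ exist if and only if $\gcd(r,c)=1$. They are classified by their determinants and have a fine moduli space isomorphic to $Y$.
\item The stack of bundles of given rank and degree is irreducible. Its general member is a direct sum of general, pairwise non-isomorphic stable bundles of the same slope. The only subbundles of that slope are the finitely many partial sums.
\item $\chi(A,B)=n_An_B(\mu(B)-\mu(A))$. If $\mu^+(A)<\mu^-(B)$, then $\Hom(B,A)=0$ and $\Ext^1(A,B)=0$. If $\mu^-(A)>1$, then $A$ is generated.
\item If $A$ is stable and $\mu(A)>1$, then $M_A$ is stable and $H^0(M_A^*)=H^0(A)^*$.
\end{enumerate}
For (1)--(3), see \cite{at,tu}. For (4), note that $M_A[1]$ is the image of $A$ under the spherical twist by $\cO_Y$, which is an autoequivalence \cite{st}. So $M_A$ is simple, and the inclusion $H^0(A)^*\subset H^0(M_A^*)$ is an equality by Riemann--Roch.
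\end{remark}

From now on we fix two non-isogenous elliptic curves $Y_1$, $Y_2$, and we put
\[
t:=g-1.
\]
Given distinct points $p_1,\dots,p_t\in Y_1$ and distinct points $q_1,\dots,q_t\in Y_2$, let $X_0$ be the stable curve of genus $g$ obtained by identifying each $p_i$ with $q_i$. Write $\Gamma:=q_1+\dots+q_t$.

Let $G$ be a bundle on $X_0$, with restrictions $G_j$ to $Y_j$. We call $G$ \emph{well glued} if $G_1$ and $G_2$ are semistable and there are no non-zero proper subbundles $G_j'\subset G_j$, with $\mu(G_j')=\mu(G_j)$ for $j=1,2$, whose fibres agree at every node.

\begin{lemma}\label{smooth}
Let $(E,V)$ be a coherent system on $X_0$ such that $E$ is well glued and the Petri map is injective. Then the general curve of genus $g$ carries a coherent system $(E',V')$ of the same type, with injective Petri map, such that $E'$ is stable and $h^0(E')\le h^0(E)$. If in addition $(E,V)$ is generated and $M_{V,E}$ is well glued, we can take $(E',V')$ to be generated with $M_{V',E'}$ stable.
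\end{lemma}

\begin{proof}
We first show that any deformation of a well glued bundle $G$ along a one-parameter smoothing of $X_0$ is stable on the geometric generic fibre. Suppose not. After a finite base change, a subbundle contradicting stability has a flat limit $G'\subset G$. This limit has the same rank $r$ on both components, $0<r<n_G$, and $\chi(G')\ge r\chi(G)/n_G$. Consider
\begin{equation}\label{eqres}
0\lra G_2(-\Gamma)\lra G\lra G_1\lra0 .
\end{equation}
Let $G_1'$ be the image of $G'$ in $G_1$, and write $G'\cap G_2(-\Gamma)=G_2'(-\Gamma)$. By semistability,
\[
\chi(G')=\deg G_1'+\deg G_2'(-\Gamma)\le r\mu(G_1)+r\mu(G_2(-\Gamma))=r\chi(G)/n_G .
\]
So equality holds, and each $G_j'$ is a subbundle of $G_j$ of slope $\mu(G_j)$. A local section of $G'$ restricts on $Y_2$ to a section of $G_2'$. Hence the fibres of $G_1'$ and $G_2'$ agree at the nodes, a contradiction.

Now consider the stack of stable curves equipped with a bundle and $k$ sections. Along a small extension of the curve, the bundle always extends. The obstruction to extending the sections lies in $\Hom(V,H^1(E))$, and changing the extension of $E$ changes it by the cup product map
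\[
H^1(E\otimes E^*)\lra\Hom(V,H^1(E)).
\]
This map is the transpose of the Petri map. So the stack is smooth over $\overline{\mathcal M}_g$ on the open set where the Petri map is injective. In particular $(E,V)$ deforms along a smoothing of $X_0$. By semicontinuity and the first paragraph, the deformation has all the required properties. These are open conditions on smooth curves, and a smooth morphism is open, so they are achieved on the general curve.
\end{proof}

\section{The bundles $N_Z(A)$}\label{secN}

Let $Z=\{(p_1,q_1),\dots,(p_s,q_s)\}\subset Y_1\times Y_2$, with the $q_i$ distinct. For a generated bundle $A$ on $Y_1$, define a bundle $N_Z(A)$ on $Y_2$ by
\begin{equation}\label{eqN}
0\lra N_Z(A)\lra H^0(A)\otimes\cO_{Y_2}\lra\bigoplus_{i=1}^s A|_{p_i}\otimes\CC_{q_i}\lra0 .
\end{equation}
If $A$ is semistable and $y:=n_A/d_A\in(0,1)$, then $N_Z(A)$ has rank $d_A$ and slope $-sy$. Our object is to bound its Harder--Narasimhan slopes. The answer depends on the arithmetic of $y$.

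A \emph{Farey interval} is an open interval whose endpoints $u/h$ and $u'/h'$ satisfy $|uh'-u'h|=1$, with $h,h'>0$. Recall that two Farey intervals are disjoint or nested, and that a fraction in such an interval has denominator at least $h+h'$. For $s\ge1$, we call a Farey interval \emph{$s$-bad} if $s$ divides $h$ or $h'$. A rational number is \emph{$s$-good} if it lies in no $s$-bad interval. Thus every fraction with denominator at most $s$ is $s$-good.

Let $y\in(0,1)$ be rational. If $y$ is $s$-good, put $y_-=y_+=y$. Otherwise let $(y_-,y_+)\subset(0,1)$ be the largest of the finitely many $s$-bad intervals containing $y$. Note that $(1-y)_-=1-y_+$.

\begin{lemma}\label{farey}
The numbers $y_-$ and $y_+$ are $s$-good. If $y\ge1/s$, then
\[
\frac{s-1}{s}\,y<y_-\le y_+<\frac{s}{s-1}\,y .
\]
\end{lemma}

\begin{proof}
We may assume that $y$ is not $s$-good. An $s$-bad interval containing $y_-$ or $y_+$ would strictly contain $(y_-,y_+)$, which proves the first assertion. Write $y_-=u/h$ and $y_+=u'/h'$. If $y\ge 1/s$, then $y_-\ge1/s$ because $1/s$ is $s$-good. So $uh'$ and $u'h$ are consecutive positive integers, one of which is divisible by $s$. Hence $y_+/y_-\le s/(s-1)$.
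\end{proof}

\begin{proposition}\label{key}
Let $0<r<c$ be coprime integers such that $r/c$ is $s$-good. Then $N_Z(A)$ is semistable for a general stable bundle $A$ of rank $r$ and degree $c$ and a general $Z$ of length $s$.
\end{proposition}

\begin{proof}
Suppose not. Since semistability is open, $N_Z(A)$ is then never semistable. We shall construct an $s$-bad interval containing $r/c$.

\emph{Step 1: a family of bundles on an abelian surface.}
Let $Y'\simeq Y_1$ be the moduli space of stable bundles of rank $r$ and degree $c$ on $Y_1$, and let $\mathcal A$ be a universal bundle on $Y'\times Y_1$. The integral transform $\Phi_0:D^b(Y_1)\to D^b(Y')$ with kernel $\mathcal A$ is an equivalence \cite{bri}. It sends a line bundle $P_1$ of degree $0$ to a simple, hence stable, bundle $\mathcal V$ of rank $c$. It sends $\CC_p$ to the bundle $\mathcal A_p:=\mathcal A|_{Y'\times p}$ of rank $r$. Let $\gamma$ and $\delta$ be the degrees of $\mathcal V$ and $\mathcal A_p$. Then
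\begin{equation}\label{eqdet}
c\delta-r\gamma=\chi(\mathcal V,\mathcal A_p)=\chi(P_1,\CC_p)=1 .
\end{equation}
The product of $\Phi_0$ with the identity on $Y_2$ is an equivalence $\Phi:D^b(Y_1\times Y_2)\to D^b(\Sigma)$, where $\Sigma:=Y'\times Y_2$.

Let $H$ be the variety of pairs $(Z,P)$, with $Z$ as above and $P=P_1\boxtimes P_2\in\operatorname{Pic}^0(Y_1\times Y_2)$. It is an open subset, of dimension $2s+2$, of the moduli space of rank one sheaves $I_Z\otimes P$. Put $\cG:=\Phi(I_Z\otimes P)$. The bundles $A\otimes P_1$ are generated, so $\cG$ is a vector bundle, given by
\[
0\lra\cG\lra\mathcal V\boxtimes P_2\lra\bigoplus_{i=1}^s\mathcal A_{p_i}\boxtimes\CC_{q_i}\lra0 .
\]
Since $\Phi$ is an equivalence, the Kodaira--Spencer map of this family identifies the tangent space of $H$ with $\Ext^1(\cG,\cG)$. The restriction of $\cG$ to a general fibre $Y'\times\{q\}$ is the stable bundle $\mathcal V$. Its restriction to $\{A\}\times Y_2$ is $N_Z(A\otimes P_1)\otimes P_2$, which is not semistable.

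For a sheaf $W$ on $\Sigma$, put $v(W):=(\rho,a,b,\chi)$. Here $\rho$ is the rank, $a$ and $b$ are the degrees of $c_1(W)$ on $Y'\times\{q\}$ and $\{A\}\times Y_2$ respectively, and $\chi=\chi(W)$. As $Y'$ and $Y_2$ are not isogenous, the two fibres generate the N\'eron--Severi group of $\Sigma$. So
\[
\langle v(W),v(W')\rangle:=-\chi(W,W')=ab'+a'b-\rho\chi'-\rho'\chi .
\]
This form is even. We have $v:=v(\cG)=(c,\gamma,-sr,-s\delta)$ and $v^2=2s$.

\emph{Step 2: a wall.}
Put $\mu_\theta:=((1-\theta)a+\theta b)/\rho$. For rational $\theta\in(0,1)$ this is the slope with respect to an ample class. Work over the geometric generic point of $H$, and consider subsheaves $W\subset\cG$ with $0<\rho<c$. All of them satisfy $\mu_0(W)<\mu_0(\cG)$, and some satisfy $\mu_1(W)>\mu_1(\cG)$. For the latter, $(\rho,b)$ takes finitely many values and $a$ is bounded above. Hence there is a smallest $\theta\in(0,1)$ for which $\mu_\theta(W)=\mu_\theta(\cG)$ for some $W$. It is rational, and $\cG$ is strictly $\mu_\theta$-semistable.

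Choose a filtration of $\cG$ whose quotients $G_1,\dots,G_e$ are torsion-free and $\mu_\theta$-stable of slope $\mu_\theta(\cG)$; here $e\ge2$. It spreads out to a filtration with flat, fibrewise stable quotients over a variety $H'$ \'etale over $H$. Write $v_i:=v(G_i)=(\rho_i,a_i,b_i,\chi_i)$.

Take tangent vectors $\xi,\eta\in\Ext^1(\cG,\cG)$ at a closed point of $H'$. Let $\xi_i,\eta_i\in\Ext^1(G_i,G_i)$ be their Kodaira--Spencer classes for the family $G_i$. Then
\[
\operatorname{tr}(\xi\circ\eta)=\sum_{i=1}^e\operatorname{tr}(\xi_i\circ\eta_i)\quad\text{in }H^2(\cO_\Sigma).
\]
Indeed, this $2$-form is a K\"unneth component of the trace of the square of the Atiyah class, which is additive in exact sequences (see \cite[Chapter 10]{hl}). The left side is non-degenerate by Serre duality \cite{muk}. So the linear map $\xi\mapsto(\xi_1,\dots,\xi_e)$ is injective. Since $\cG$ and the $G_i$ are simple, this gives $v^2+2\le\sum(v_i^2+2)$, that is,
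\begin{equation}\label{eqtree}
\sum_{i<j}\langle v_i,v_j\rangle\le e-1 .
\end{equation}

\emph{Step 3: one of the $v_i$, say $w$, satisfies $w^2=0$ and $\langle v,w\rangle=1$.}
We have
\begin{equation}\label{eqpair}
\frac{2\langle v_i,v_j\rangle}{\rho_i\rho_j}=\frac{v_i^2}{\rho_i^2}+\frac{v_j^2}{\rho_j^2}
-2\Big(\frac{a_i}{\rho_i}-\frac{a_j}{\rho_j}\Big)\Big(\frac{b_i}{\rho_i}-\frac{b_j}{\rho_j}\Big).
\end{equation}
Bogomolov's inequality gives $v_i^2\ge0$. Since $\mu_\theta(G_i)=\mu_\theta(G_j)$, the two brackets have opposite signs or both vanish. So $\langle v_i,v_j\rangle\ge0$, with equality if and only if $v_i$ and $v_j$ are isotropic and proportional.

Join distinct indices $i,j$ by an edge if $\langle v_i,v_j\rangle>0$. The resulting graph is complete multipartite. It has at least two parts because $v^2>0$, so it is connected. By \eqref{eqtree} it is a tree, and $\langle v_i,v_j\rangle=1$ on each edge. If $e\ge3$, there are two non-adjacent vertices. They are isotropic and have the same neighbours, so in a tree they have exactly one neighbour; take either of them for $w$. If $e=2$, then \eqref{eqpair} reads
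\[
2=\frac{\rho_2}{\rho_1}v_1^2+\frac{\rho_1}{\rho_2}v_2^2 .
\]
As the form is even, one of $v_1$, $v_2$ is isotropic; take it for $w$.

\emph{Step 4: the Farey interval.}
Since $w$ is isotropic of positive rank, there are integers $\sigma_1,\sigma_2>0$ and $\tau_1,\tau_2$ such that
\[
w=(\sigma_1\sigma_2,\ \tau_1\sigma_2,\ \sigma_1\tau_2,\ \tau_1\tau_2).
\]
Put
\[
u:=\delta\sigma_1-r\tau_1,\quad h:=\gamma\sigma_1-c\tau_1,\quad u':=-\tau_2,\quad h':=s\sigma_2,
\]
and $x:=rh'-cu'$. Then $uh'-u'h=\langle v,w\rangle=1$, and $cu-rh=\sigma_1$ by \eqref{eqdet}. It follows that
\begin{equation}\label{eqrc}
(r,c)=x\,(u,h)+\sigma_1(u',h').
\end{equation}
Moreover
\[
\mu_0(v)-\mu_0(w)=\frac{h}{c\sigma_1},\qquad \mu_1(w)-\mu_1(v)=\frac{x}{c\sigma_2}.
\]
As $\mu_\theta(v)=\mu_\theta(w)$, either $xh>0$ or $x=h=0$. In the second case $h'=1$, and $r/c$ is an integer by \eqref{eqrc}, which is false. So $xh>0$, and \eqref{eqrc} shows that $r/c$ lies strictly between $u/h$ and $u'/h'$. These are the endpoints of an $s$-bad interval, contrary to the hypothesis.
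\end{proof}

\begin{theorem}\label{slopes}
Let $k>n$ and $y:=n/k$. For a general bundle $E_1$ of rank $n$ and degree $k$ on $Y_1$ and a general $Z$ of length $s$,
\[
-sy_+\le\mu^-(N_Z(E_1))\le\mu^+(N_Z(E_1))\le-sy_- .
\]
In particular, if $k\le sn$, then
\begin{equation}\label{eqslopes}
-\frac{s^2}{s-1}\,y<\mu^-(N_Z(E_1))\le\mu^+(N_Z(E_1))<-(s-1)y .
\end{equation}
\end{theorem}

\begin{proof}
By Remark \ref{remell}(2), we may replace $E_1$ by a general stable bundle $A$ of slope $1/y$. We begin with the upper bound. It is clear if $y_-=0$, and it is Proposition \ref{key} if $y_-=y$. So let $0<y_-<y$. By Lemma \ref{farey} and Proposition \ref{key}, $N_Z(A')$ is semistable of slope $-sy_-$ for all $A'$ in a non-empty open set $U$ of stable bundles of slope $1/y_-$. An injection $A\to\bigoplus A_j'$ with $A_j'\in U$ induces an injection $N_Z(A)\to\bigoplus N_Z(A_j')$, so it is enough to find one.

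Choose a homomorphism from $A$ to such a finite direct sum whose kernel $R$ has the least possible rank. Then every homomorphism from $A$ to a member of $U$ vanishes on $R$. Take $A'\in U$ different from all the $A_j'$. Then $\Hom(A',A/R)=0$, so
\[
\chi(A/R,A')=\hom(A/R,A')=\hom(A,A')=\chi(A,A').
\]
Thus $\chi(R,A')=0$. A non-zero $R$ would have $\mu(R)\le\mu(A)<\mu(A')$, so $R=0$.

For the lower bound, dualising \eqref{eqN} and using Remark \ref{remell}(4) gives
\[
N_Z(A)^*(-q_1-\dots-q_s)\simeq N_Z(M_A^*).
\]
Indeed, both sides consist of the sections of $H^0(A)^*\otimes\cO_{Y_2}$ whose value at each $q_i$ annihilates $M_A|_{p_i}$. Now $M_A^*$ is a general stable bundle of slope $1/(1-y)$. The upper bound for this bundle says that $-\mu^-(N_Z(A))-s\le-s(1-y_+)$, as required. Finally, \eqref{eqslopes} follows from Lemma \ref{farey}.
\end{proof}

\begin{remark}\label{remsplit}
If $k\ge sn$ and $Z$ is general, then $H^1(E_1(-\sum p_i))=0$. So $H^0(E_1)\to\bigoplus E_1|_{p_i}$ is surjective and
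\[
N_Z(E_1)\simeq\cO_{Y_2}^{\oplus(k-sn)}\oplus\bigoplus_{i=1}^s\cO_{Y_2}(-q_i)^{\oplus n}.
\]
\end{remark}

\section{$B(n,d,k)$ and the Brill--Noether curve}\label{secB}

Fix $(n,d,k)$ with $k>n$, and put $y:=n/k$ and $l:=k-d+nt$. Let $E_1$ be a general bundle of rank $n$ and degree $k$ on $Y_1$. Then $V:=H^0(E_1)$ has dimension $k$ and generates $E_1$. Let $Z$ be general of length $t$, and let $X_0$ be the corresponding nodal curve. We write
\[
N:=N_Z(E_1),\qquad N_i:=N_{Z\setminus\{(p_i,q_i)\}}(E_1),\qquad S_i:=\ker(V\to E_1|_{p_i}).
\]
Thus $V\otimes\cO_{Y_2}(-\Gamma)\subset N\subset N_i\subset V\otimes\cO_{Y_2}$.

Let $F$ be a semistable bundle of rank $n$ and degree $-l$ on $Y_2$. Then $E_2:=F(\Gamma)$ has degree $d-k$. Restricting a homomorphism $\phi:N\to F$ to $V\otimes\cO_{Y_2}(-\Gamma)$ and twisting by $\Gamma$, we obtain
\[
\phi':V\otimes\cO_{Y_2}\lra E_2 .
\]
Choose a local coordinate $z$ at $q_i$ and a splitting $V=S_i\oplus Q_i$. Near $q_i$ we have $N=(S_i\otimes\cO)\oplus(Q_i\otimes z\cO)$ and $N_i=V\otimes\cO$. Hence $\phi'(q_i)$ vanishes on $S_i$ and induces a linear map
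\[
f_i:E_1|_{p_i}\lra E_2|_{q_i}.
\]
The same description shows that $\phi\mapsto f_i$ fits in an exact sequence
\begin{equation}\label{eqglue}
0\to\sHom(N_i,F)\to\sHom(N,F)\to\Hom(E_1|_{p_i},E_2|_{q_i})\otimes\CC_{q_i}\to0 .
\end{equation}
If all the $f_i$ are isomorphisms, they glue $E_1$ and $E_2$ to a bundle $E$ on $X_0$, and the two evaluation maps agree at the nodes. In this way $\phi$ defines a coherent system $(E,V)$ of type $(n,d,k)$ on $X_0$.

\begin{proposition}\label{glue}
Suppose that
\begin{equation}\label{eqhyp}
\mu^+(N_i)<\mu(F)=-l/n\qquad\text{for }i=1,\dots,t.
\end{equation}
Then, for general $F$ and general $\phi$, all the $f_i$ are isomorphisms, $E$ is well glued, and the Petri map of $(E,V)$ is injective. If $l>0$, then $V=H^0(E)$.
\end{proposition}

\begin{proof}
By \eqref{eqhyp}, $\Ext^1(N_i,F)=0$. So \eqref{eqglue} shows that, for each $i$, the linear map
\[
\Hom(N,F)\lra\Hom(E_1|_{p_i},E_2|_{q_i}),\qquad\phi\mapsto f_i,
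\]
is surjective. Hence all the $f_i$ are isomorphisms for general $\phi$. By Remark \ref{remell}(2), each of $E_1$ and $E_2$ has only finitely many non-zero proper subbundles of its own slope. A general $f_1$ matches no two of these, so $E$ is well glued. If $l>0$, then $H^0(F)=0$, and \eqref{eqres} gives $h^0(E)\le h^0(E_1)=k$.

The restriction of $\omega_{X_0}$ to each component is the line bundle defined by the nodes. So there is an exact sequence
\[
0\lra E_1^*\lra E^*\otimes\omega_{X_0}\lra F^*\lra0,
\]
and $H^0(E^*\otimes\omega_{X_0})$ injects into $H^0(F^*)$. An element of the kernel of the Petri map is therefore determined by a homomorphism $\kappa:F\to V\otimes\cO_{Y_2}$, and $\phi'\circ\kappa=0$. The kernel of $\phi'(q_i)$ is exactly $S_i$, so $\kappa$ takes values in $N$. Since $\Hom(F,N)\subset\Hom(F,N_1)=0$, we obtain $\kappa=0$.
\end{proof}

\begin{theorem}\label{thmA}
Let $k,l>n$. Suppose either that $kl\le n^2(g-3)$, or that $kl<n^2(g-2)$ and $k/\gcd(n,k)\le g-2$.
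\begin{enumerate}
\item[(i)] A general curve of genus $g$ carries a stable bundle of rank $n$ and degree $d$ with $h^0=k$ and injective Petri map. In particular, $B(n,d,k)$ has a generically smooth component of dimension $\beta(n,d,k)$.
\item[(ii)] Every smooth curve of genus $g$ carries a semistable bundle of rank $n$ and degree $d$ with $h^0\ge k$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) By Proposition \ref{glue} and Lemma \ref{smooth}, we need only verify \eqref{eqhyp}. Apply Theorem \ref{slopes} with $s=t-1=g-2$. Under the first hypothesis, $l>n$ gives $k\le sn$, so by \eqref{eqslopes}
\[
\mu^+(N_i)<-\frac{(g-3)n}{k}\le-\frac ln .
\]
Under the second, $y$ is $s$-good, and $\mu^+(N_i)=-(g-2)n/k<-l/n$.

(ii) Write the given curve as the special fibre of a smooth family over a discrete valuation ring whose generic fibre satisfies (i). After a finite base change, the bundle of (i) has a semistable limit by Langton's theorem \cite{lan}. The limit has $h^0\ge k$ by semicontinuity.
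\end{proof}

Mercat asked for a function $h$, as large as possible, such that $B(n,d,k)$ is non-empty whenever $k/n<h(d/n)$ \cite[Question 3.2]{new}. We obtain the following.

\begin{corollary}
Let $X$ be a general curve of genus $g$, let $\mu=d/n$, and suppose that $3\le\mu\le2g-5$. Then $B(n,d,k)\ne\emptyset$ whenever
\[
0<\frac kn\le\frac12\Big(\mu-g+1+\sqrt{(\mu-g+1)^2+4(g-3)}\Big).
\]
\end{corollary}

\begin{proof}
The inequality says that $kl\le n^2(g-3)$, so Theorem \ref{thmA} applies if $k,l>n$. It is known that $B(n,d,k)\neq\emptyset$ when $k\le n<d$ \cite{bgmmn}. The case $0<l\le n$ follows from this by Serre duality, and the case $l\le0$ from Riemann--Roch.
\end{proof}

The Brill--Noether curve is given by the same formula with $g-3$ replaced by $g-1$.

\begin{remark}\label{remsharp}
A semistable bundle with $n<d<2n$ has $h^0\le n+(d-n)/g$ \cite{mer}. So $B(n,d,k)=\emptyset$ for
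\[
(n,d,k)=(2gj,\ 3gj,\ 2gj+j+1),\qquad j\ge1.
\]
For $g\ge3$ these types have $k,l>n$, and $\beta(n,d,k)/n^2\to(g-1)/(4g^2)$ as $j\to\infty$. Thus the hypothesis $\beta>2n^2$ cannot be weakened to one of smaller order in $n$, even for fixed $g$. We do not claim that the constant $2$ is optimal.
\end{remark}

\section{$T(n,d,n+m)$ and Butler's conjecture}\label{secT}

We keep the notation of Section \ref{secB}, with $k=n+m$. Until Theorem \ref{thmB} we assume that
\begin{equation}\label{eqB}
n\le m,\qquad d>2k,\qquad d\ge k+\frac{nmt}{k}+2n .
\end{equation}
Equivalently,
\begin{equation}\label{eqB2}
y\le\tfrac12,\qquad d_F>k-tn,\qquad\mu(F)\ge2-ty .
\end{equation}
We shall show that a general $\phi:N\to F$ is surjective and that its kernel is a general bundle. This requires the following estimates.

\begin{lemma}\label{estimates}\
\begin{enumerate}
\item[(i)] Condition \eqref{eqhyp} holds, and $\mu^+(N)<\mu(F)-1$.
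\item[(ii)] If $B$ is a stable bundle on $Y_2$ with $\mu^-(N)\le\mu(B)\le\mu^+(N)$, then $\hom(B,N)<\chi(B,F)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $k\le(t-1)n$, then $\mu^+(N_i)<-(t-2)y<\mu(F)$ by \eqref{eqslopes} and \eqref{eqB2}. Otherwise $ty<2$, and $\mu^+(N_i)\le0<\mu(F)$. This proves \eqref{eqhyp}. For the rest we distinguish two cases.

\emph{Case 1: $k\ge tn$.} Here $N$ is described by Remark \ref{remsplit}. If $k>tn$, then $\mu^+(N)=0$ and $\mu(F)>1$. If $k=tn$, then $\mu^+(N)=-1$ and $\mu(F)\ge1$. This proves (i). In (ii), write $\mu(B)=-x$ with $0\le x\le1$. Then $\hom(B,\cO_{Y_2})\le n_B$. Also $\hom(B,\cO_{Y_2}(-q_i))=0$ unless $B\simeq\cO_{Y_2}(-q_i)$, which requires $x=1$ and happens for at most one $i$. Hence
\[
\hom(B,N)\le n_B(k-tn+nx)<n_B(d_F+nx)=\chi(B,F).
\]

\emph{Case 2: $k<tn$.} Now $y>1/t$, and $t\ge3$ because $k\ge2n$. By \eqref{eqslopes}, $\mu^+(N)<-(t-1)y<\mu(F)-1$, which proves (i).

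For (ii), add $j\ge1$ general points to $Z$. We obtain a subsheaf of $N$ of colength $jn$ whose slopes are all less than $-(t+j-1)y$, again by \eqref{eqslopes}. So
\[
\hom(B,N)\le j\,n\,n_B\qquad\text{if }\mu(B)\ge-(t+j-1)y .
\]
We compare this with $\chi(B,F)=n\,n_B(\mu(F)-\mu(B))$. If $\mu(B)\ge-ty$, take $j=1$; we have $\mu(F)-\mu(B)>1$ by (i). If $-(t+1)y\le\mu(B)<-ty$, take $j=2$; we have $\mu(F)-\mu(B)>2$ by \eqref{eqB2}.

There remains the case $\mu(B)<-(t+1)y$. We have $\mu^-(N_1)\ge-(t+1)y$. For $k\le(t-1)n$ this follows from \eqref{eqslopes}, since $(t-1)^2\le(t+1)(t-2)$. For $k>(t-1)n$ it follows from Remark \ref{remsplit}, since $(t+1)y>1$. So $\Ext^1(B,N_1)=0$, and therefore
\[
\dim\Ext^1(B,N)\le\hom(B,N_1/N)=n\,n_B .
\]
Write $\mu(B)=-ty-\epsilon$. By \eqref{eqslopes}, $\epsilon<ty/(t-1)$. Since $my=n(1-y)$ and $y>1/t$, this gives $m\epsilon<n$. Now $\chi(B,N)=n_Bk\epsilon$, so
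\[
\hom(B,N)\le n_B(k\epsilon+n)<n\,n_B(\epsilon+2)\le\chi(B,F).\qedhere
\]
\end{proof}

Let $\mathcal Q$ be the open subset of the Quot scheme of $N$ which parametrises exact sequences
\[
0\lra K\stackrel{\psi}{\lra}N\stackrel{\phi}{\lra}F\lra0
\]
with $F$ a semistable bundle of rank $n$ and degree $-l$.

\begin{proposition}\label{quot}
The scheme $\mathcal Q$ is non-empty and irreducible. Its general point is given by a general homomorphism $\phi$ to a general bundle $F$. It is also given by a general homomorphism $\psi$ from a general bundle $K$ of rank $m$ and degree $k-d$. Moreover $\mu(K)<\mu^-(N)$.
\end{proposition}

\begin{proof}
By Lemma \ref{estimates}(i), for every semistable $F$ the bundle $\sHom(N,F)$ is generated and has $H^1=0$. So the pairs $(F,\phi)$ form a vector bundle over an irreducible stack. The non-surjective linear maps $\CC^k\to\CC^n$ have codimension $m+1\ge2$, so a general $\phi$ is surjective. This proves the first two assertions. Since $\mu^+(K)\le\mu^+(N)<\mu(F)$, we have $\Ext^1(K,F)=0$. So $\mathcal Q$ is smooth of dimension $\chi(K,F)$.

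Consider the locus $\mathcal Q'\subset\mathcal Q$ where $\mu^+(K)\ge\mu^-(N)$. At a point of $\mathcal Q'$, choose a stable subbundle $B\subset K$ of slope $\mu^+(K)$. There are finitely many possibilities for $(n_B,d_B)$; fix one. The isomorphism class of $B$ depends on one parameter, and its embedding in $N$, up to scalars, on $\hom(B,N)-1$ parameters. By Lemma \ref{estimates}(ii), the subbundle $B\subset N$ therefore depends on fewer than $\chi(B,F)$ parameters.

Now fix $B\subset N$. All slopes of $K/B$ are at most $\mu(B)<\mu(F)$. So the tangent space to the Quot scheme of $N/B$ at the quotient $F$ has dimension
\[
\hom(K/B,F)=\chi(K,F)-\chi(B,F).
\]
It follows that $\dim\mathcal Q'<\dim\mathcal Q$.

The pairs $(K,\psi)$, with $K$ of rank $m$ and degree $k-d$ satisfying $\mu^+(K)<\mu^-(N)$ and with $\psi\in\Hom(K,N)$, also form a vector bundle over an irreducible stack. Those for which $\psi$ is injective and its cokernel is a semistable bundle form an open subset, which maps onto the non-empty set $\mathcal Q\setminus\mathcal Q'$. This proves the remaining assertions.
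\end{proof}

\begin{proposition}\label{kernel}
The coherent system $(E,V)$ on $X_0$ defined by a general point of $\mathcal Q$ is generated, and $M_{V,E}$ is well glued.
\end{proposition}

\begin{proof}
By Proposition \ref{glue}, the $f_i$ are isomorphisms, so $\phi'$ is surjective along $\Gamma$. Away from $\Gamma$ it coincides with $\phi$. So $(E,V)$ is generated. The kernel of $\phi'$ has fibre $S_i$ at $q_i$, so it is contained in $N$ and hence equals $K$. Thus $M_{V,E}$ is obtained from $M_{E_1}$ and $K$ by identifying their fibres at the nodes as subspaces of $V$. By Remark \ref{remell} and Proposition \ref{quot}, each of $M_{E_1}$ and $K$ is a direct sum of pairwise non-isomorphic stable bundles of the same slope.

Suppose that $M_{V,E}$ is not well glued. Then there are a decomposition $E_1=E'\oplus E''$ into non-zero partial sums, and a non-zero partial sum $K'$ of $K$, such that $K'|_{q_i}=M_{E'}|_{p_i}$ for all $i$. We have $N=N_Z(E')\oplus N''$, where $N'':=N_Z(E'')$. The component $K'\to N''$ of $\psi$ then takes values in the subsheaf
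\[
N^\circ:=H^0(E'')\otimes\cO_{Y_2}(-\Gamma)\subsetneq N''.
\]
Since $\mu(K')<\mu^-(N)$, we have $\hom(K',N'')=\chi(K',N'')>0$. Since $K'$ is general,
\[
\hom(K',N^\circ)=\max\{0,\chi(K',N^\circ)\}<\chi(K',N'').
\]
So $\psi$ lies in one of finitely many proper linear subspaces of $\Hom(K,N)$. This contradicts Proposition \ref{quot}.
\end{proof}

\begin{theorem}\label{thmB}
Let $X$ be a general curve of genus $g\ge2$ and let $n,m\ge1$. Suppose that $d>2(n+m)$ and
\begin{equation}\label{eqfinal}
d\ge n+m+\frac{nm(g-1)}{n+m}+2\min\{n,m\}.
\end{equation}
\begin{enumerate}
\item[(i)] There is a generated coherent system $(E,V)$ of type $(n,d,n+m)$ on $X$ such that $E$ and $M_{V,E}$ are stable and the Petri map is injective. It lies in $T(n,d,n+m)$ and is $\alpha$-stable for all $\alpha>0$.
\item[(ii)] The spaces $S_0(n,d,n+m)$ and $S_0(m,d,n+m)$ have generically smooth components of dimension $\beta(n,d,n+m)$ between which $D$ is a birational map.
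\end{enumerate}
\end{theorem}

\begin{proof}
(i) If $n\le m$, then \eqref{eqB} holds. The existence of $(E,V)$ follows from Lemma \ref{estimates}(i), Propositions \ref{glue}, \ref{quot} and \ref{kernel}, and Lemma \ref{smooth}. By \eqref{eqM}, the Petri maps of $(E,V)$ and of $D(E,V)$ both have kernel $H^0(M_{V,E}\otimes E^*\otimes\omega_X)$. As the hypotheses are symmetric in $n$ and $m$, the case $n>m$ follows by taking dual spans. The stability of $E$ and $M_{V,E}$ gives $(E,V)\in T(n,d,n+m)$, and every member of this set is $\alpha$-stable for all $\alpha>0$ \cite[Theorem 4.1]{bmgno}.

(ii) The two spaces are smooth of dimension $\beta(n,d,n+m)=\beta(m,d,n+m)$ at $(E,V)$ and $D(E,V)$ respectively. By \cite[Lemma 3.2 and Proposition 3.8]{bmgno}, $D$ is an isomorphism between their open subsets $T(n,d,n+m)$ and $T(m,d,n+m)$. So it is birational on the components through these points.
\end{proof}

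\begin{remark}
The hypothesis $d>2(n+m)$ cannot simply be omitted. For $g=2$, it is shown in \cite[Example 3.7]{bmgno} that $T(n,d,n+m)=\emptyset$ when $3n+2a<d<4n+2a$ and $m=d-2n-a$ for a positive integer $a$. These types satisfy \eqref{eqfinal} as soon as $a\ge2n$.
\end{remark}

\end{document}
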